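# Dimension-free Berry–Esseen bounds for projection parameters in proportional dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a linear contrast of the least squares projection parameter, with no model assumption and finitely many moments. We construct an estimator and a standard error whose studentized ratio is within $C/\sqrt n$ of the normal law for every dimension $d$ up to a constant multiple of $n$. The assumptions are implied by those of Chang, Kuchibhotla and Rinaldo, who needed $d=o(n^{2/3})$. The best later range was $d\log^2 n=o(n)$. With only four moments on the covariates, the estimator is efficient whenever $d=o(n)$, and this range is necessary. A randomized version runs in polynomial time.

## 1. Problem and previous results

Let $Z_i=(X_i,Y_i)\in\mathbb R^d\times\mathbb R$, $1\le i\le n$, be i.i.d. and square integrable, with $\Sigma=\mathbb EXX^\top$ invertible. For a given $c\neq0$ put
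$$\beta=\Sigma^{-1}\mathbb EXY,\qquad \varepsilon=Y-X^\top\beta,\qquad \theta=c^\top\beta,\qquad \sigma^2=\mathbb E(c^\top\Sigma^{-1}X\varepsilon)^2\in(0,\infty).$$
The target is $\theta$, and $\sigma^2$ is the efficient (sandwich) variance. We do not assume that $\mathbb E[Y\mid X]$ is linear. Ordinary least squares can then have bias of order $d/n$, so it can fail once $d\gtrsim\sqrt n$.

Previous work has extended this range as follows.

- Chang, Kuchibhotla and Rinaldo [5, Theorem 5 and Corollary 2] studentize a bias-corrected estimator. With 12 moments on the covariates and 6 on the errors, their Berry–Esseen bound is, up to logarithms,
$$n^{-1/3}+\sqrt{d/n}+d^{3/2}/n. \tag{1}$$
Lin et al. [12] reach essentially the same range, $d\ll n^{2/3}$, for jackknifed $Z$-estimators.
- Chang and Kuchibhotla [4] prove asymptotic normality when $d\log^2(en)=o(n)$, under fourth moment conditions. To my knowledge this is the widest range previously known.
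- For related bilinear forms with bounded data, higher-order influence function estimators are asymptotically normal when $d\lesssim n/\log^3n$ [13, 14].

The $\sqrt n$-inference results I know for $d\asymp n$ use additional structure, such as a (nearly) correct regression model or knowledge of the design distribution [3, 8]. Lu [15] treats correctly specified models with $d>n$.

## 2. New results

Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $L^p$ norm. Let $x=\Sigma^{-1/2}X$. For $p\in\{2,4\}$ and $K\ge1$ we use the following condition.

**Condition $\mathrm M_p(K)$.** For every unit vector $a$,
$$\|a^\top x\|_{2p}\le K,\qquad \|(a^\top x)\varepsilon\|_p\le K\sigma/|\Sigma^{-1/2}c|.$$

The hypotheses of [5, Theorem 5] imply $\mathrm M_4(K)$. In their notation, $q_x\ge8$ and $1/q_x+1/q\le1/4$, so Hölder's inequality gives $K=\max(K_x,\,K_xK_y\underline\lambda^{-1/2})$.

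### The estimator

Reserve three pilot samples, each of size $m$. Call the remaining $N=n-3m$ observations $Z_1,\dots,Z_N$.

Let $\hat\Sigma_1,\hat\Sigma_2$ be the sample Gram matrices of the first two pilot samples. Let $\tilde\beta$ be the least squares estimate from the first. Define
$$\ell(X)=\max_{j=1,2}X^\top\hat\Sigma_j^{-1}X,\qquad \Omega=\Big(\frac1m\sum_{i\in\text{pilot }3}X_iX_i^\top\mathbf 1\{\ell(X_i)\le\sqrt{dm}\}\Big)^{-1}.$$
If one of these inverses does not exist, set $\Omega=0$ and $\tilde\beta=0$. With $k=\lceil3\log_2n\rceil$, let
$$\Lambda_Z(b)=b+\Omega X(Y-X^\top b),\qquad h(Z_1,\dots,Z_k)=c^\top\Lambda_{Z_1}\circ\dots\circ\Lambda_{Z_k}(\tilde\beta).$$
Let $Uf$ be the average of a kernel $f$ over all ordered tuples of distinct indices in $[N]$. Let $f\otimes f'$ be the product of two kernels evaluated on disjoint arguments. The estimator and its standard error are
$$\hat\theta=Uh,\qquad \hat s^2=\big(\hat\theta^2-U[h\otimes h]\big)_+ .$$
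A ratio with denominator $\hat s=0$ is read as $0$.

In both theorems, $C_0$ and $C$ depend only on $K$, and we assume
$$n\ge C_0,\qquad \max(C_0d,\sqrt n)\le m\le n/6. \tag{2}$$
The choice $m=\lceil\sqrt{nd}\,\rceil$ requires no knowledge of $K$ and satisfies (2) for every $d\le n/C_0^2$.

We write $\mathbb E_0$ for expectation given the pilot samples. Statements about $\mathbb E_0$ hold on a pilot event $\mathcal E$ with $\mathbb P(\mathcal E)\ge1-C/\sqrt n$.

**Theorem 1.** Under $\mathrm M_4(K)$ and (2),
$$\sup_t\Big|\mathbb P\Big(\frac{\hat\theta-\theta}{\hat s}\le t\Big)-\Phi(t)\Big|\le\frac C{\sqrt n}.$$
Moreover, there is a deterministic $v\in[1,1+Cd/n]$ with $\mathbb E_0|N\hat s^2/\sigma^2-v|\le C/\sqrt n$.

Thus (1) is replaced by the classical rate of the one-dimensional Student statistic. Wald intervals have length of order $\sigma/\sqrt n$ and coverage error $O(n^{-1/2})$, even when $d\asymp n$. With $m=\lceil\max(C_0d,\sqrt n)\rceil$ we get $n\hat s^2/\sigma^2=1+O(d/n)+O_P(n^{-1/2})$.

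**Theorem 2.** Let $\psi=c^\top\Sigma^{-1}X\varepsilon/\sigma$ and $\hat T=\sqrt N(\hat\theta-\theta)/\sigma$. Under $\mathrm M_2(K)$ and (2),
$$\mathbb E_0\Big(\hat T-\frac1{\sqrt N}\sum_{i\le N}\psi_i\Big)^2\le\frac{Cd}n,\qquad \mathbb E_0\hat T^2\le1+\frac{Cd}n,$$
$$\sup_t|\mathbb P(\hat T\le t)-\Phi(t)|\le C\,\mathbb E\big[\psi^2\min(1,|\psi|/\sqrt N)\big]+C\sqrt{d/n}.$$

So four moments give $\sqrt n$-consistency in proportional dimension. If $d=o(n)$, $m=o(n)$ and $\psi$ satisfies Lindeberg's condition, then $\sqrt n(\hat\theta-\theta)/\sigma\Rightarrow \mathcal N(0,1)$. This removes the factor $\log^2 n$ from the range in [4].

Section 7 gives a polynomial-time version. It also shows that the order of the dimension range and the order $d/n$ of the excess variance cannot be improved. I do not determine the largest admissible ratio $d/n$, and the constants in the proofs are very large.

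**Method and credit.** The estimator is a Neumann-series $U$-statistic, in the tradition of [4, 11, 13, 16]. The standard error comes from the classical unbiased variance estimator for $U$-statistics [19].

The usual variance bound for the term of order $r$ is $r!\,(Cd/n)^{r-1}$. The factorial costs logarithms, because $r$ reaches $\log n$. Lemma 3 removes it by showing that each place where products of observations fail to line up gains a small power of $n$. This is similar in spirit to the suppression of crossings in [2]. The same lemma controls the standard error and the normal approximation.

### Normalization

The procedure is equivariant under linear changes of $X$ and under rescaling of $c$ and $Y$. We may therefore assume that $\Sigma=I$, that $c=u$ is a unit vector, and that $\sigma=1$. Put
$$\Delta=I-xx^\top,\qquad \xi=x\varepsilon,\qquad \rho=d/N .$$
Both $\Delta$ and $\xi$ are centered. By (2), $\rho\le1/(3C_0)$ and $N\ge n/2$. Taking $C_0$ large makes $\rho$ as small, and $N$ as large, as we need.

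Index tuples always have distinct entries, and $(N)_r$ is the falling factorial.

## 3. A bound on diagrams

A *chain* of length $r$ is a kernel
$$f(Z_1,\dots,Z_r)=u^\top Q_1\Delta_1Q_2\Delta_2\cdots Q_{r-1}\Delta_{r-1}Q_r\zeta_r .$$
Here the $Q_j$ are deterministic matrices with $\|Q_j\|\le1$. The last factor is $\zeta=\xi$, or $\zeta=\Delta w$ for a fixed $w$ with $|w|\le1$. A chain is centered in each argument. Under $\mathrm M_p(K)$, for unit vectors $a,a'$,
$$\|a^\top\Delta a'\|_p\le2K^2,\qquad \|a^\top\zeta\|_p\le2K^2. \tag{3}$$

Fix chains $f_1,\dots,f_p$ of lengths $r_1,\dots,r_p\le k$, and let $R=\sum r_a$. The pairs $(a,j)$ with $j\le r_a$ are *positions*, and $a$ is the *row*. Index tuples $I_1,\dots,I_p$ partition the positions according to equality of indices. The expectation $\mathbb E\prod_af_a(Z_{I_a})$ depends only on this partition $\pi$; call it $\operatorname{val}(\pi)$. It vanishes if some class is a singleton.

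A *diagram* is a partition in which each class has at least two positions and at most one position from each row. Its classes are the vertices of a loopless multigraph. Each pair of consecutive positions in a row gives an edge, so there are $L=R-p$ edges.

If $\pi$ has $\nu$ vertices, at most $N^\nu$ systems of tuples induce it. Define its weight by
$$w(\pi)=N^{\nu+p/2-R}\,|\operatorname{val}(\pi)|.$$

**Lemma 3.** Under $\mathrm M_p(K)$ and (2), the quantity $100^R\sum_\pi w(\pi)$ is at most

1. $C$, for the sum over all diagrams;
2. $C\rho$, for the sum over all diagrams, if $p=2$ and $R\ge4$;
3. $C/N$, for the sum over connected diagrams, if $p=4$;
4. $C/N^2$, for the sum over diagrams with at least two classes of size four.

**Proof.** Let $\chi=R-2\nu\ge0$. Call an edge *simple* if no other edge has the same endpoints. Let $s$ be the number of simple edges, and call $\delta=s+6\chi$ the *defect* of $\pi$.

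A factor $\Delta$ has two vector *slots*, and a factor $\zeta$ has one. Each edge joins two slots through a matrix $Q$. The first slot of each row is filled by the fixed vector $Q_1^\top u$.

*Step 1: a spanning tree bound.* If $\pi$ is connected, then
$$|\operatorname{val}(\pi)|\le(2K^2)^R\,d^{L-\nu+1}. \tag{4}$$

Taking the expectation at a vertex $o$ gives a multilinear form in the slots at $o$. Since $|o|\le p$, Hölder's inequality and (3) bound this form by $(2K^2)^{|o|}$ on unit vectors. By independence, $\operatorname{val}(\pi)$ is the contraction of these forms along the edges.

Fix a spanning tree. On each of the other $L-\nu+1$ edges write $Q=\sum_j(Qe_j)e_j^\top$. This produces $d^{L-\nu+1}$ terms. In each term, all slots outside the tree hold vectors of norm at most one. A leaf is then a linear form, that is, a vector, and absorbing it into its neighbor multiplies the two bounds. Removing leaves one at a time bounds the term by $(2K^2)^R$.

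*Step 2: a matching bound.* Degrees are at most 8. Choose simple edges greedily. After each choice, discard all edges that touch one of its endpoints or a neighbor of an endpoint; there are at most 128 of these. We obtain $\mu$ vertex-disjoint simple edges, no two of them joined by an edge, with $s/128\le\mu\le R/4$. We claim that
$$|\operatorname{val}(\pi)|\le(4K^2)^R\,d^{(L-\mu)/2}. \tag{5}$$

At each nonterminal position replace $\Delta$ by $x'x'^\top-xx^\top$, where $x'$ is a fresh independent copy of $x$ for each position. This does not change the expectation. Expanding gives at most $2^R$ terms. In each term every slot $g$ carries a random vector $y_g$, and the families of vectors at different vertices are independent.

Set $(q_g,K_g)=(2p,K)$ at nonterminal positions and $(q_g,K_g)=(p,2K^2)$ at terminal ones. Then
$$\|a^\top y_g\|_{q_g}\le K_g|a|,\qquad \big\||y_g|\big\|_{q_g}\le K_g\sqrt d,\qquad \sum_{g\text{ at }o}\frac1{q_g}\le1,\qquad \prod_gK_g\le(2K^2)^R.$$
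The second inequality follows from the first by Minkowski's inequality applied to $|y_g|^2$.

Condition on the vectors at unmatched vertices. The conditional expectation factors over the matched edges. For a matched edge $oo'$, the factor is $\eta_o^\top Q\eta_{o'}$, where
$$\eta_o=\mathbb E\Big[y_{g_0}\prod_{g\text{ at }o,\ g\ne g_0}a_g^\top y_g\Big].$$
Here $g_0$ is the slot of the matched edge, and the expectation is over the vectors at $o$. Each $a_g$ is fixed by the conditioning. Its norm is at most that of the vector in the partner slot, or at most one for a first slot. By Hölder's inequality, $|\eta_o|\le\prod_{g\text{ at }o}K_g\prod_{g\ne g_0}|a_g|$.

Now take absolute values and integrate the unmatched vertices one at a time, again by Hölder's inequality. There are three kinds of slot.

- A first slot contributes $K_g$.
- A slot whose partner is not yet integrated contributes $K_g$ times the norm of the partner vector.
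- A slot whose partner is already integrated appears only through $|y_g|$, and contributes $K_g\sqrt d$.

So each unmatched edge costs one factor $\sqrt d$, and matched edges cost none. This proves (5).

Put $\rho_R=\rho^{(R/4-2)_+}$. Since $\nu+p/2-R=-(\chi+L)/2$, the bound (5) gives
$$w(\pi)\le(4K^2)^RN^{-(\chi+\mu)/2}\rho^{(L-\mu)/2}\le(4K^2)^RN^{-(\chi+\mu)/2}\rho_R. \tag{6}$$
Also, $(\chi+\mu)/2\ge\delta/256$.

*Step 3: counting.* There are at most $3^RR^{12+3t}$ diagrams of defect at most $t$.

Call a position $(a,j)$ *inherited* if $j\ge2$, the classes of $(a,j-1)$ and $(a,j)$ both have size two, and the edge between them is not simple. The parallel edge must then join the two other positions in these classes. So if $(a,j-1)$ is paired with $(a',j')$, then $(a,j)$ is paired with $(a',j'\pm1)$.

At most $3\chi$ positions lie in classes of size greater than two. Hence at most $p+s+6\chi\le4+t$ positions are not inherited. Label each inherited position by its sign, and each other position by a star. For each star, record its class, in at most $R^3$ ways. Reading each row from left to right recovers $\pi$. This proves the count.

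*Step 4: summation.* Since $R\le4k=O(\log N)$, we have $R^3N^{-1/256}\le N^{-1/300}\le1/2$ for large $N$. By (6) and Step 3, the diagrams with $\delta\ge600$ have total weight at most
$$2N^{-2}R^{12}(12K^2)^R\rho_R .$$

There are at most $3^RR^{1812}$ other diagrams. In the four cases of the lemma, each has weight at most $(4K^2)^R\rho_R$ times $1$, $\rho$, $N^{-1}$ and $N^{-2}$ respectively:

1. This is (6).
2. Here $\nu=R/2$ and $\pi$ is connected. So (4) gives $w(\pi)\le(2K^2)^R\rho^{R/2-1}$.
3. Here (4) gives $w(\pi)\le(2K^2)^RN^{-1}\rho^{L-\nu+1}$, and $L-\nu+1\ge(R/2-3)_+$.
4. Here $\chi\ge4$, and (6) applies.

Finally, $N^{-2}\le\rho$, and $R^{1812}(1200K^2)^R\rho_R$ is bounded in $R$ once $\rho^{1/4}\le1/(2400K^2)$. ∎

## 4. The pilot

We use the following case of Tikhomirov's theorem [18]. Let $y_1,\dots,y_m$ be i.i.d. centered vectors in $\mathbb R^D$ with identity covariance. Suppose $m\ge2D$ and $\sup_{|a|=1}\|a^\top y\|_4\le\kappa$. Then, with probability at least $1-1/D$,
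$$\Big\|\frac1m\sum_i y_iy_i^\top-I\Big\|\le C_T\Big(\frac{\max_i|y_i|^2}m+\kappa^2\sqrt{\frac Dm}\Big(1+\log^4\frac mD\Big)\Big), \tag{7}$$
where $C_T$ is an absolute constant.

**Lemma 4.** Under $\mathrm M_2(K)$ and (2), the event
$$\mathcal E=\{\|I-\Omega\|\le1/4,\ \ |\tilde\beta-\beta|\le n^{1/4}\}$$
has probability at least $1-C/\sqrt n$.

**Proof.** Let $\tau=\sqrt{dm}$ and $\lambda\in\{\tau/2,2\tau\}$. Put $y=x\mathbf 1\{|x|^2\le\lambda\}$ and $\Xi=\mathbb Eyy^\top\preceq I$. By the Cauchy–Schwarz and Markov inequalities, $\|I-\Xi\|\le K^2\sqrt{d/\lambda}\le1/10$ for large $C_0$.

Let $D=\lfloor m/C_0\rfloor\ge d$. Multiply $\Xi^{-1/2}y$ by an independent random sign, and append $D-d$ further independent signs. The resulting vector is centered and isotropic. It has $\kappa\le4K$ and squared norm at most $4m/\sqrt{C_0}$. So the right side of (7) is at most $1/10$ for large $C_0$.

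Now restrict to the first $d$ coordinates. With probability at least $1-C/m$, for all three pilot samples and both values of $\lambda$,
$$\Big\|\frac1m\sum_i x_ix_i^\top\mathbf 1\{|x_i|^2\le\lambda\}-I\Big\|\le\frac15. \tag{8}$$
In particular $\hat\Sigma_1,\hat\Sigma_2\succeq\frac45I$, so $\ell(x)\le2|x|^2$ for all $x$.

For $x_i\ne0$ in the third pilot sample, let $a=x_i/|x_i|$. Then $x_i^\top\hat\Sigma_j^{-1}x_i\ge|x_i|^2/(a^\top\hat\Sigma_ja)$. By independence and Chebyshev's inequality, the probability that $a^\top\hat\Sigma_ja>2$ for both $j=1,2$ is at most $(K^4/m)^2$. A union bound gives $\ell(x_i)\ge|x_i|^2/2$ for all these $i$, outside a further event of probability $K^8/m$.

Therefore $\Omega^{-1}$ lies, in the semidefinite order, between the two truncated Gram matrices in (8). Its eigenvalues lie in $[4/5,6/5]$, which gives $\|I-\Omega\|\le1/4$.

Finally, (8) gives $|\tilde\beta-\beta|\le\frac54|\bar\xi|$, where $\bar\xi$ is the mean of $\xi$ over the first pilot sample. Since $\mathbb E|\bar\xi|^2\le K^2d/m\le K^2$ and $m\ge\sqrt n$, Markov's inequality finishes the proof. ∎

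## 5. Reduction to a statistic that does not involve the pilot

From now on we fix a pilot in $\mathcal E$, and write $\mathbb E$ for $\mathbb E_0$. Define
$$g_r=u^\top\Delta_1\cdots\Delta_{r-1}\xi_r,\qquad g=\sum_{r\le k}g_r,\qquad T_r=\sqrt N\,Ug_r,\qquad T=\sum_{r\le k}T_r,$$
$$V=N\big((Ug)^2-U[g\otimes g]\big),\qquad \hat V=N\big(\hat\theta^2-U[h\otimes h]\big).$$

We need a randomized representation of these statistics. Permute $[N]$ uniformly at random and cut out $2k$ disjoint groups of size $\lfloor N/2k\rfloor$. For a kernel $f$ with at most $k$ arguments, let $U'f$ be its average over tuples whose entries lie in distinct groups among the first $k$. Define $U''f$ in the same way from the last $k$ groups.

These averages do not change if arguments are renamed or dummy arguments are added. Averaging over the permutation gives
$$\mathbb E[U'f\mid Z]=Uf,\qquad \mathbb E[U'f\,U''f'\mid Z]=U[f\otimes f'],$$
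where $Z=(Z_1,\dots,Z_N)$. Hence
$$\hat V=-N\operatorname{Cov}(U'h,U''h\mid Z),\qquad V=-N\operatorname{Cov}(U'g,U''g\mid Z). \tag{9}$$

**Lemma 5.** Under $\mathrm M_2(K)$ and (2), we have $\|U'h-\theta\|_2\le C/\sqrt N$ and
$$\|\hat T-T\|_2+\|\hat V-V\|_1\le C/n. \tag{10}$$

**Proof.** We have $(k)_r\ge(k!)^{r/k}\ge(k/2.75)^r$ and $k\lfloor N/2k\rfloor\ge N/4$. So $U'$ gives each $r$-tuple a weight of at most $(11/N)^r$. By Lemma 3(1) with $p=2$, every chain $f$ of length $r\le k$ satisfies
$$\|U'f\|_2\le CN^{-1/2}(0.11)^r. \tag{11}$$

Let $B=I-\Omega$, $b=\tilde\beta-\beta$ and $M_i=I-\Omega x_ix_i^\top=B+\Omega\Delta_i$. The identity $\Lambda_{Z_i}(w)-\beta=M_i(w-\beta)+\Omega\xi_i$ gives
$$h-\theta=\sum_{j=1}^ku^\top M_1\cdots M_{j-1}\Omega\xi_j+u^\top M_1\cdots M_kb. \tag{12}$$
Expand each $M_i$. Up to renaming arguments, the first sum is
$$\sum_{r=1}^k\ \sum_{\substack{j_1,\dots,j_r\ge0\\ j_1+\dots+j_r\le k-r}}u^\top B^{j_1}\Omega\Delta_1\cdots B^{j_{r-1}}\Omega\Delta_{r-1}B^{j_r}\Omega\xi_r .$$
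Since $\sum_{j\ge0}B^j\Omega=I$, the inner sum without its upper constraint equals $g_r$. Each term is a chain multiplied by $(5/4)^r4^{-(j_1+\dots+j_r)}$. The coefficients of the omitted terms therefore sum to at most
$$(5/4)^r\,2^{-(k-r)}\sum_{j_1,\dots,j_r\ge0}2^{-(j_1+\dots+j_r)}=5^r2^{-k}.$$

The last term of (12) expands into the constant $u^\top B^kb$ and chains ending in a factor $\Delta w$. The chains of length $r$ have total coefficient at most $|b|\binom kr(5/4)^r4^{-(k-r)}\le|b|\,5^r2^{-k}$.

By (11), $\|U'g\|_2\le C/\sqrt N$ and
$$\|U'h-\theta-U'g\|_2\le C(1+|b|)2^{-k}\le Cn^{-2}.$$
The same bounds hold for $U''$. Conditional Jensen's inequality now bounds $\|\hat T-T\|_2$. Equation (9) and the Cauchy–Schwarz inequality bound $\|\hat V-V\|_1$. ∎

For a tuple $I$ of length $r\le k$, write $g_I=N^{1/2-r}g_r(Z_I)$. Let $\alpha_r=N^r/(N)_r$, which lies in $[1,2]$ for $r\le2k$. Then $T=\sum_I\alpha_{|I|}g_I$.

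The $T_r$ are centered and orthogonal, and $T_1=N^{-1/2}\sum_i\psi_i$. Lemma 3(2) gives
$$\sum_{r\ge2}r\,\mathbb ET_r^2\le C\rho,\qquad v:=\mathbb ET^2\in[1,1+C\rho]. \tag{13}$$
Also $\mathbb EV=v$, because $\mathbb Eg=0$.

Let $\mathbb E_i$ integrate out $Z_i$, and put $D_i=\mathrm{Id}-\mathbb E_i$. Then $D_ig_I=g_I\mathbf 1\{i\in I\}$.

**Proof of Theorem 2.** The two moment bounds follow from (10) and (13).

For the distributional bound we use Chen and Shao [7, Theorem 2.1]. For a standardized independent sum $T_1=N^{-1/2}\sum_i\psi_i$ and a square-integrable function $A$ of the sample, it states that
$$\sup_t|\mathbb P(T_1+A\le t)-\Phi(t)|\le6.1\,\mathbb E\big[\psi^2\min(1,|\psi|/\sqrt N)\big]+\mathbb E|T_1A|+\frac1{\sqrt N}\sum_i\mathbb E|\psi_iD_iA|.$$
Take $A=T-T_1$. Then $\mathbb EA^2\le\sum_i\mathbb E(D_iA)^2=\sum_{r\ge2}r\,\mathbb ET_r^2$. By Cauchy–Schwarz and (13), the last two terms are at most $C\sqrt\rho$.

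By (10), Markov's inequality and Lemma 4, replacing $T$ by $\hat T$ and removing the conditioning costs $C/\sqrt n$. ∎

## 6. Proof of Theorem 1

Assume $\mathrm M_4(K)$. For a function $F$ of the sample, let $\partial_iF=F-F^{(i)}$, where $F^{(i)}$ has $Z_i$ replaced by an independent copy $Z_i'$.

When we apply Lemma 3 below, we also sum over the lengths of the chains. The factor $100^{-R}$ absorbs this sum and any fixed power of $R$.

### 6.1 Quadratic statistics

**Lemma 6.** Let $\mathcal Q=\sum_{I,J}a(I,J)g_Ig_J$, with deterministic coefficients. Suppose $|a(I,J)|\le4|I||J|$ always, and $|a(I,J)|\le4|I||J|/N$ when $I\cap J=\emptyset$. Then
$$\operatorname{Var}\mathcal Q\le\tfrac12\sum_i\mathbb E(\partial_i\mathcal Q)^2\le C/N.$$

**Proof.** The first inequality is the Efron–Stein inequality. By exchangeability of $Z_i$ and $Z_i'$, the middle expression equals
$$\sum_i\mathbb E[\mathcal Q\,\partial_i\mathcal Q]=\sum_{I,J,I',J'}a(I,J)a(I',J')\sum_i\Big(\mathbb E[g_Ig_Jg_{I'}g_{J'}]-\mathbb E[g_Ig_Jg_{I'}^{(i)}g_{J'}^{(i)}]\Big).$$
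Only indices $i\in(I\cup J)\cap(I'\cup J')$ contribute, and there are at most $R$ of them. Restrict the inner sum to these, and bound the two expectations separately.

Consider the first expectation. If $I\cap J$ and $I'\cap J'$ are both nonempty, the diagram is connected, and Lemma 3(3) gives a total of $C/N$. Otherwise one coefficient supplies a factor $1/N$, and Lemma 3(1) applies.

In the second expectation, give $Z_i'$ the label $N+1$. We obtain a system of four tuples in $[N+1]$ that uses the label $N+1$. Each such system arises from at most $R$ choices of $i$. A diagram with $\nu$ vertices is induced by at most $\nu N^{\nu-1}$ such systems. So Lemma 3(1) again gives a total of $C/N$. ∎

The statistic $V$ has this form. For $|I|=r$ and $|J|=s$, its coefficient is $\alpha_r\alpha_s$ if the tuples meet, and $\alpha_r\alpha_s-\alpha_{r+s}$ otherwise. The ratio $\alpha_r\alpha_s/\alpha_{r+s}$ is the probability that two independent random tuples are disjoint, so it lies in $[1-rs/N,1]$. By Lemma 6 and symmetry in the observations,
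$$\|V-v\|_2\le C/\sqrt N,\qquad \|\partial_iV\|_2\le C/N. \tag{14}$$
Together with (10), this proves the second assertion of Theorem 1.

### 6.2 Differences

Put $W=T/\sqrt v$ and $G=v^{-1/2}\sum_rT_r/r$. Then $\sum_iD_iG=W$. Hence, for every square-integrable function $F$ of the sample,
$$\mathbb E[WF]=\tfrac12\sum_i\mathbb E[\partial_iG\,\partial_iF]. \tag{15}$$

Let $A$ be either $W$ or $G$. Expanding fourth powers and using parts 1, 3 and 4 of Lemma 3 gives
$$\mathbb EA^4\le C,\qquad \sum_i\mathbb E(D_iA)^4\le C/N,\qquad \sum_{i\ne j}\mathbb E(D_iD_jA)^4\le C/N^2 .$$
Indeed, all four tuples contain $i$ in the second sum, and both $i$ and $j$ in the third. By symmetry and the identity $\partial_i=\partial_iD_i$, for $i\neq j$,
$$\|D_iA\|_4+\|\partial_iA\|_4\le C/\sqrt N,\qquad \|\partial_jD_iA\|_4+\|\partial_j\partial_iA\|_4\le C/N. \tag{16}$$

Define
$$\Gamma=\tfrac12\sum_i\mathbb E[\partial_iG\,\partial_iW\mid Z],\qquad \Theta=\sum_i\mathbb E\big[\,|\partial_iG|\,\partial_iW\bigm|Z\big].$$

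**Lemma 7.** $\|\Gamma-1\|_2+\|\Theta\|_2\le C/\sqrt N$.

**Proof.** Let $\omega_i$ be either $D_i(D_iG\,D_iW)$ or the $i$th summand of $\Theta$. In both cases $\mathbb E_i\omega_i=0$. In the second case this holds because $|\partial_iG|\partial_iW$ changes sign when $Z_i$ and $Z_i'$ are swapped.

By (16), Hölder's inequality and $\|D_j\,\cdot\|_2\le\|\partial_j\,\cdot\|_2$,
$$\|\omega_i\|_2\le C/N,\qquad \|D_j\omega_i\|_2\le CN^{-3/2}\quad(j\ne i).$$
The $D_i$ are commuting orthogonal projections, and $D_i\omega_i=\omega_i$. So $\mathbb E\omega_i\omega_j=\mathbb E[D_j\omega_i\,D_i\omega_j]$. It follows that $\mathbb E(\sum_i\omega_i)^2\le C/N$, which proves the bound on $\Theta$.

Next, $\mathbb E[\partial_iG\,\partial_iW\mid Z]=D_iG\,D_iW+\mathbb E_i[D_iG\,D_iW]$. Therefore
$$\Gamma=\sum_iD_iG\,D_iW-\tfrac12\sum_iD_i(D_iG\,D_iW).$$
We have just bounded the second sum. The first satisfies Lemma 6, with $a(I,J)=\alpha_{|I|}\alpha_{|J|}|I\cap J|/(v|I|)$. Finally, $\mathbb E\Gamma=\mathbb EW^2=1$ by (15). ∎

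### 6.3 Normal approximation after studentization

We adapt the monotonicity argument of Shao and Zhang [17]; see also [9].

Let $1+S$ be $\sqrt{V_+/v}$ clipped to the interval $[3/4,5/4]$. Then $S$ is a 1-Lipschitz function of $V/v$ that vanishes at $1$. By (14),
$$\|S\|_2\le C/\sqrt N,\qquad \|\partial_iS\|_2\le C/N. \tag{17}$$
Fix $t\ge0$ and put $F=W-tS$, so that $\{W/(1+S)\le t\}=\{F\le t\}$.

The function
$$f(y)=\sqrt{2\pi}\,e^{y^2/2}\,\Phi(y\wedge t)\,\big(1-\Phi(y\vee t)\big)$$
solves Stein's equation $f'(y)-yf(y)=\mathbf 1\{y\le t\}-\Phi(t)$, which we also use to define $f'(t)$. The functions $f$, $f'$ and $yf(y)$ are bounded by one in absolute value, and $yf(y)$ is increasing [6, Lemma 2.3].

Put $H(y)=yf(y)+\mathbf 1\{y>t\}$. Then $H$ is increasing, $|H|\le2$, and $|f'(y)-f'(y')|\le|H(y)-H(y')|$. Integrating $f'$ between $F^{(i)}$ and $F$ gives
$$|\partial_if(F)-f'(F)\,\partial_iF|\le\partial_iF\cdot\partial_iH(F).$$
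By (15), and then by swapping $Z_i$ with $Z_i'$,
$$\Big|\mathbb E[Wf(F)]-\tfrac12\sum_i\mathbb E[f'(F)\,\partial_iG\,\partial_iF]\Big|\le\tfrac12\sum_i\mathbb E\big[|\partial_iG|\,\partial_iF\,\partial_iH(F)\big]=\sum_i\mathbb E\big[|\partial_iG|\,\partial_iF\,H(F)\big].$$

Now substitute $\partial_iF=\partial_iW-t\,\partial_iS$ and use Stein's equation. With $\Psi=t\,(|f|+|f'|+|H|)(F)$, we obtain
$$|\mathbb P(F\le t)-\Phi(t)|\le\mathbb E|\Gamma-1|+2\,\mathbb E|\Theta|+\mathbb E\Big[\Psi\Big(|S|+\sum_i|\partial_iG||\partial_iS|\Big)\Big]. \tag{18}$$

We claim that $\Psi\le C(1+|W|)$, uniformly in $t$.

- If $F\le t/2$, the formula for $f$ and Mills' inequality give $(|f|+|f'|+|H|)(F)\le C(1+t)e^{-3t^2/8}$.
- If $F>t/2$, then $W=F+tS>t/4$, so $\Psi\le4t\le16|W|$.

Hence $\|\Psi\|_4\le C$. By (16) and (17), the last term of (18) is at most
$$C\|S\|_2+C\sum_i\|\partial_iG\|_4\|\partial_iS\|_2\le C/\sqrt N.$$
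Lemma 7 bounds the other two terms. For negative $t$, apply the same argument to $(-W,-G)$ and take one-sided limits. We have proved
$$\sup_t\big|\mathbb P\big(W/(1+S)\le t\big)-\Phi(t)\big|\le C/\sqrt N. \tag{19}$$

### 6.4 Conclusion

By (10), (14) and Markov's inequality, the following all hold with probability at least $1-C/\sqrt n$:
$$|\hat T-T|\le n^{-1/2},\qquad |\hat V-V|\le n^{-1/2},\qquad |V/v-1|\le1/4 .$$
On this event the clipping is inactive, and
$$\frac{\hat\theta-\theta}{\hat s}=\frac{\hat T}{\sqrt{\hat V}}=(1+\epsilon_1)\frac W{1+S}+\epsilon_2,\qquad |\epsilon_1|+|\epsilon_2|\le C/\sqrt n .$$
Since $(1+|t|)\Phi'(t)$ is bounded, such perturbations change the bound (19) by at most $C/\sqrt n$. Averaging over the pilot and using Lemma 4 completes the proof. ∎

## 7. Computation and optimality

**Proposition 8.** There is a randomized version of $(\hat\theta,\hat s)$ that satisfies Theorems 1 and 2 and uses $O(n^5d^2\log n)$ arithmetic operations.

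**Proof.** We use the dynamic program of color coding [1], which Hopkins and Steurer [10] applied to estimators built from self-avoiding walks. Random permutations are also used for computation in [4].

Draw the groups of Section 5. Let $\bar\Lambda_j$ be the average of the affine maps $\Lambda_{Z_i}$ over group $j$. For subsets $A\subseteq[k]$, define
$$b_\emptyset=\tilde\beta,\qquad b_A=\frac1{|A|}\sum_{j\in A}\bar\Lambda_j(b_{A\setminus\{j\}}).$$
Because the maps are affine, $U'h=c^\top b_{[k]}$. The same recursion computes $U''h$. The cost is $O((2^kk+n)d^2)=O(n^3d^2\log n)$.

Repeat this with $n^2$ independent permutations. Replace $\hat\theta$ by the sample mean of the values $U'h$. Replace $\hat V/N$ by minus the empirical covariance of the pairs $(U'h,U''h)$, and take its positive part as $\hat s^2$.

Let $a=\sqrt N(U'h-\theta)$ and $a'=\sqrt N(U''h-\theta)$. Given the pilot they are independent, since they use disjoint observations. By Lemma 5, each of $a$, $a'$ and $aa'$ has bounded second moment. Their Monte Carlo means are therefore within $C/n$, in $L^2$, of their conditional means given $Z$.

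By (9) and Cauchy–Schwarz, (10) holds for the new estimators. The proofs of both theorems use the estimators only through (10). ∎

The lower bound is the classical flat-prior argument. Fix $q\in(0,1]$. Let $X=q^{-1/2}\eta X_0$ and $Y=X^\top\beta+\varepsilon$, where $\eta\sim\mathrm{Bernoulli}(q)$, $X_0\sim\mathcal N(0,I_d)$ and $\varepsilon\sim\mathcal N(0,1)$ are independent. Take $c=e_1$. Then $\sigma=1$, and $\mathrm M_4(2q^{-3/8})$ holds for every $\beta$.

**Proposition 9.** In this model, every possibly randomized estimator $\tilde\theta$ and every $t>0$ satisfy
$$\inf_\beta\mathbb P_\beta\big(\sqrt n\,|\tilde\theta-\theta|\le t\big)\le2\Phi(t\gamma)-1,\qquad \gamma^2=\frac{\mathbb E(M-d+1)_+}{qn},\quad M\sim\mathrm{Bin}(n,q).$$

**Proof.** Let $\mathbf X$ be the design matrix, and use the prior $\beta\sim\mathcal N(0,\lambda^{-1}I)$. The posterior of $\theta$ is normal, with precision
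$$P_\lambda=\min_{w:\,w_1=1}\big(|\mathbf Xw|^2+\lambda|w|^2\big).$$
So the Bayes probability of the event is at most $\mathbb E[2\Phi(t\sqrt{P_\lambda/n})-1]$.

As $\lambda\downarrow0$, $P_\lambda$ decreases to the squared distance from the first column of $\mathbf X$ to the span of the others. Given that $M$ rows are nonzero, this has the law of $\chi^2_{(M-d+1)_+}/q$. Apply dominated convergence, and then Jensen's inequality to the concave function $y\mapsto\Phi(t\sqrt y)$. ∎

This has two consequences.

- For $q=1$ we have $\gamma^2=(1-(d-1)/n)_+$. If $d/n\to\rho_*<1$, no estimator can have a centered normal limit, uniformly in $\beta$, with variance below $\sigma^2/(1-\rho_*)$. So $d=o(n)$ is necessary for efficiency, and the order $d/n$ of the excess variance is sharp.
- For $d\ge qn$ we have $\gamma^2\le(1+\sqrt n)/(qn)\to0$, so no estimator is uniformly $\sqrt n$-consistent. A restriction of the form $d\le n/C(K)$, with $C(K)\to\infty$ as $K\to\infty$, is therefore unavoidable.

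## References

1. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42 (1995).
2. A. Bandeira, M. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. *Invent. Math.* 234 (2023).
3. M. Cattaneo, M. Jansson, W. Newey. Inference in linear regression models with many covariates and heteroscedasticity. *JASA* 113 (2018).
4. W. Chang, A. K. Kuchibhotla. Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
5. W. Chang, A. K. Kuchibhotla, A. Rinaldo. Inference for projection parameters in linear regression: beyond $d=o(n^{1/2})$. arXiv:2307.00795.
6. L. H. Y. Chen, L. Goldstein, Q.-M. Shao. *Normal Approximation by Stein's Method*. Springer, 2011.
7. L. H. Y. Chen, Q.-M. Shao. Normal approximation for nonlinear statistics using a concentration inequality approach. *Bernoulli* 13 (2007).
8. X. Chen, L. Liu, R. Mukherjee. Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
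9. C. Döbler. The Berry–Esseen bound in de Jong's CLT. *Statist. Probab. Lett.* (2024).
10. S. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. *FOCS* 2017.
11. W. Kong, G. Valiant. Estimating learnability in the sublinear data regime. *NeurIPS* 2018.
12. L. Lin, F. Su, W. Mou, P. Ding, M. Wainwright. When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.
13. L. Liu, R. Mukherjee, W. Newey, J. Robins. Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
14. N. Liu, C. Li, Y. Gu, L. Liu. Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.
15. J. Lu. Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.
16. J. Robins, L. Li, E. Tchetgen, A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. arXiv:0805.3040.
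17. Q.-M. Shao, Z.-S. Zhang. Berry–Esseen bounds of normal and nonnormal approximation for unbounded exchangeable pairs. *Ann. Probab.* 47 (2019).
18. K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. *IMRN* 2018, 6254–6289.
19. Q. Wang, B. Lindsay. Variance estimation of a general U-statistic with application to cross-validation. *Statist. Sinica* 24 (2014).
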